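\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\bx}{box}
\DeclareMathOperator{\sgn}{sgn}

\title{The tower height of Ramsey numbers of\\ low-degree semialgebraic relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the tower height of the Ramsey numbers of hypergraphs defined by polynomial inequalities of a given degree. Let $t(D)=D+1$ for $D\leq 3$, and $t(D)=D$ for $D\geq 4$. We prove that an $N$-vertex $r$-uniform semialgebraic hypergraph of constant description complexity, defined by polynomials of degree at most $D$, has a clique or an independent set of size $n$ with $N\leq \tw_{t(D)}(n^{O(1)})$. The height $t(D)$ is optimal for every $D$. The best previous upper bound on the height, due to Adibelli and Tomon, was $3D^3$.
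\end{abstract}

\section{Introduction}

The Ramsey number $R_r(n)$ is the least $N$ for which every $r$-uniform hypergraph on $N$ vertices has a clique or an independent set of size $n$. Let $\tw_1(x):=x$ and $\tw_{k+1}(x):=2^{\tw_k(x)}$. By classical results of Erd\H{o}s and Rado \cite{ER52} and Erd\H{o}s, Hajnal and Rado \cite{EHR65}, for $r\geq 3$ the number $R_r(n)$ lies between $\tw_{r-1}(\Omega(n^2))$ and $\tw_r(O(n))$. So for general hypergraphs, the height of the tower is governed by the uniformity.

Hypergraphs that come from geometry are usually \emph{semialgebraic}: the vertices are points of $\R^d$, and the edges are selected by the signs of $m$ polynomials of degree at most $D$. Write $R_r^{d,D,m}(n)$ for the Ramsey number restricted to such hypergraphs, and regard $r,d,D,m$ as constants. Alon, Pach, Pinchasi, Radoi\v{c}i\'c and Sharir \cite{APPRS} showed that this function is polynomial for $r=2$. Conlon, Fox, Pach, Sudakov and Suk \cite{CFPSS} proved $R_r^{d,D,m}(n)\leq \tw_{r-1}(n^{O(1)})$ in general, and showed that the height $r-1$ is needed when $d,D,m$ are large in terms of $r$; see also \cite{EMRS}.

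The dependence on $r$ can disappear when the other parameters are small. Bukh and Matou\v{s}ek \cite{BM} obtained a double exponential bound for $d=1$, and Jin and Tomon \cite{JT} proved $R_r^{d,1,m}(n)\leq 2^{n^{O(1)}}$. Recently, Adibelli and Tomon \cite{AT} discovered that the height is bounded in terms of the degree alone:
$$R_r^{d,D,m}(n)\leq \tw_{3D^3}(n)$$
for large $n$. They noted that the height must be at least $D-1$. In fact, it must be at least $D$. The orientation of $D+1$ points in $\R^D$ is the sign of a polynomial of degree $D$, and B\'ar\'any, Matou\v{s}ek and P\'or \cite{BMP}, building on \cite{EMRS}, showed that its Ramsey function is a tower of height $D$. We find the correct height for every degree.

\begin{theorem}\label{thm:main}
Let $t(D)=D+1$ for $D\in\{1,2,3\}$, and $t(D)=D$ for $D\geq 4$. For all positive integers $r,d,D,m$,
$$R_r^{d,D,m}(n)\leq \tw_{t(D)}(n^{O(1)}).$$
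Moreover, if $r,d,m$ are sufficiently large with respect to $D$, then $R_r^{d,D,m}(n)\geq \tw_{t(D)}(\Omega(n))$.
\end{theorem}

Thus the heights are $2,3,4,4,5,6,\dots$. The upper bound is new for every $D\geq 2$, and the lower bound is new for $D=3$. For $D\geq 4$, no relation of degree $D$, whatever its uniformity, needs a higher tower than orientation in $\R^D$. The bound of \cite{AT} also holds for a larger class of \emph{quasi-algebraic} hypergraphs. Our proof uses that polynomials of bounded degree form a space of bounded dimension, and we make no claim about that class.

\medskip
\noindent\textbf{Organization.} Section \ref{sec:prelim} contains notation and auxiliary results, and Section \ref{sec:outline} sketches the argument. We prove the upper bound in Section \ref{sec:upper} and the lower bound in Section \ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base 2. For a finite ordered set $X$, let $X^{(k)}$ be the set of increasing $k$-tuples of its elements. We write $x_I$ for the subtuple of $x$ with indices in $I$, and $A<B$ if every element of $A$ precedes every element of $B$. Lengths of tuples are constants, and ground sets are assumed to be sufficiently large with respect to all constants. A \emph{polynomial subset} of $X$ is a subset of size at least $|X|^{\Omega(1)}$. A property holds for \emph{almost all} $x\in X^{(k)}$ if it fails for at most $|X|^{k-\Omega(1)}$ of them.

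\subsection{Semialgebraic hypergraphs}

We use the definition of \cite{AT}.

\begin{definition}
An $r$-uniform hypergraph on an ordered set $X\subset \R^d$ is \textbf{semialgebraic of description complexity} $(d,D,m)$ if there are polynomials $f_1,\dots,f_m:(\R^d)^r\to\R$ of total degree at most $D$ such that the truth values of $f_1(x)\leq 0,\dots,f_m(x)\leq 0$ determine whether $x\in X^{(r)}$ is an edge.
\end{definition}

For auxiliary colorings we do not keep track of degrees. A coloring of $X^{(k)}$ is \emph{semialgebraic of arity $k$} if the elements of $X$ can be given \emph{labels} in $\R^{O(1)}$ so that the color of a tuple is determined by the signs of $O(1)$ polynomials of degree $O(1)$ in its labels. The label of $x$ may contain any $O(1)$ numbers that depend only on $x$. By the Tarski--Seidenberg theorem, first-order formulas of constant size over the reals may be used in place of polynomial inequalities.

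A function on $X^{(r)}$ is \emph{$k$-determined} if its value at $x$ is determined by the colors of the subtuples of $x$ in $O(1)$ semialgebraic colorings of arity at most $k$. A set is \emph{homogeneous} for a coloring if all its tuples have the same color.

\begin{theorem}[\cite{APPRS,CFPSS}]\label{thm:semi}
Let $k\geq 2$. Given $O(1)$ semialgebraic colorings of arity at most $k$ on $X$, there is a set of size $n$ that is homogeneous for all of them, where $|X|\leq \tw_{k-1}(n^{O(1)})$.
\end{theorem}

For $k=2$, the version with several colorings follows by treating the color classes one by one. The case $k\geq 3$ reduces to it by the Erd\H{o}s--Rado argument, which is part (a) of Lemma \ref{lem:ER} below.

\subsection{Exponential sequences}

\begin{definition}
A \textbf{scale} is a function $\alpha:X\to[1,\infty)$ such that either $\alpha(y)\geq 2\alpha(x)$ for all $x<y$, or $\alpha(x)\geq 2\alpha(y)$ for all $x<y$. The functions $\pm\alpha$ are \textbf{signed scales}. Two increasing scales $\alpha,\beta$ are \textbf{interlaced} if $\alpha(x)\leq\beta(y)$ and $\beta(x)\leq \alpha(y)$ for all $x<y$. For two decreasing scales, these inequalities are reversed. We write $\alpha\prec\beta$ if $20d\max\alpha\leq\min\beta$.
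\end{definition}

Call a family of scales \emph{sorted} if any two members are interlaced or comparable by $\prec$. In a sorted family, interlacing is an equivalence relation, and $\prec$ orders its classes linearly.

\begin{lemma}\label{lem:sort}
Any family of $O(1)$ scales on $X$ is sorted on some polynomial subset.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:semi}, we may assume that for all scales $\alpha,\beta$ in the family, the truth values of $\alpha(x)\leq\beta(y)$ and of $\alpha(y)\leq \beta(x)$ do not depend on the pair $x<y$. If exactly one of them holds, then $\alpha,\beta$ are interlaced. If both hold, then $\alpha\prec\beta$ after deleting $O(1)$ elements from both ends of the set. If neither holds, we get $\beta\prec\alpha$ in the same way.
\end{proof}

For a signed scale $\gamma$ on $[M]=\{1,\dots,M\}$, write
$$\xi\approx\gamma(x)$$
if $\xi$ lies between $\gamma(x-g)$ and $\gamma(x+g)$ for some $g=O(\sqrt M)$. Unless $x$ is within $O(\sqrt M)$ of an end of $[M]$, this relation survives multiplying $\xi$ by a factor $\Theta(1)$, or replacing $|\gamma|$ by an interlaced scale. If $c\in\R$ is fixed, then for all but $O(\sqrt M)$ values of $x$, every $\xi\approx\gamma(x)$ satisfies
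\begin{equation}\label{eq:generic}
\sgn(c+\xi)=\sgn(c+\gamma(x))\qquad\text{and}\qquad |c+\xi|\geq |\xi|/2\geq M.
\end{equation}
Indeed, for all but $O(\sqrt M)$ values of $x$, the values of $|\gamma|$ on $[x-g,x+g]$ are at least $2M$, and they are either all above $2|c|$ or all below $|c|/2$.

\subsection{Extremal combinatorics}

\begin{lemma}\label{lem:del}
If each of $O(1)$ properties holds for almost all tuples of $X$, then there is a polynomial subset in which they hold for all tuples.
\end{lemma}

\begin{proof}
For a small constant $c>0$, a random subset of size $\lfloor |X|^c\rfloor$ contains fewer than one exceptional tuple in expectation.
\end{proof}

The Erd\H{o}s--Rado argument \cite{ER52} makes a coloring independent of its last variable. We need a version that also splits off the last variable of a real function as a factor.

\begin{lemma}\label{lem:ER}
Let $R$ be a constant, and let $U_1,\dots,U_c$ be $O(1)$ vector spaces of real functions on $X$, each of dimension $O(1)$. There are a set $X_0\subset X$ and sets $\mathcal A_l\subset U_l$ with $|\mathcal A_l|\leq\dim U_l$ such that
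\begin{itemize}
\item[$(*)$] the members of $\mathcal A_l$ have no zeros in $X_0$, and for distinct $A,A'\in\mathcal A_l$, the values of $\log|A/A'|$ at any two points of $X_0$ differ by at least $3$,
\end{itemize}
and the following holds. Assign to every increasing tuple $x$ in $X_0$ of length between $0$ and $R$ at most $R$ colorings of $\{z\in X_0:z>x\}$ with $R$ colors, and at most $R$ functions from the spaces $U_l$ with no zeros in this set. Then there is $Y\subset X_0$ of size $(\log|X|)^{\Omega(1)}$ such that for every such tuple $x$ in $Y$, on the set $\{z\in Y:z>x\}$,
\begin{itemize}
\item[(a)] every coloring assigned to $x$ is constant;
\item[(b)] for every $L\in U_l$ assigned to $x$, there is $A\in\mathcal A_l$ such that $\log|L/A|$ varies by at most $1$.
\end{itemize}
\end{lemma}

\begin{proof}
Say that a family $(\mathcal A_l)$ is \emph{separated} on $Z$ if $(*)$ holds with $Z$ in place of $X_0$. Suppose that $|\mathcal A_l|>\dim U_l$, and take a linear dependence among $\dim U_l+1$ members. At every point of $Z$, the two largest terms of the dependence have absolute values within a constant factor of each other. For a given pair of terms this can happen at only $O(1)$ points, so $|Z|=O(1)$.

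Let $e=\sum_l\dim U_l$ and $M_s=2^{n^{(R+2)(e+2-s)}}$ for $0\leq s\leq e+1$, where $n$ is the largest integer with $M_0\leq |X|$. Let $s$ be maximal such that some family with $\sum_l|\mathcal A_l|=s$ is separated on a set $X_0$ of size $M_s$. Then $s\leq e$.

Let $Z\subset X_0$ with $|Z|\geq M_{s+1}$, and let $L\in U_l\setminus\mathcal A_l$ have no zeros in $Z$. Take a maximal $Q\subset Z$ on which the family remains separated after adding $L$ to $\mathcal A_l$. Then $|Q|<M_{s+1}$. Hence $\mathcal A_l\neq\emptyset$, and for every $z\in Z$ there are $A\in\mathcal A_l$ and $z'\in Q$ such that the values of $\log|L/A|$ at $z$ and $z'$ differ by less than 3. So for some $A$, the function $\log|L/A|$ varies by at most 1 on a set of $\Omega(|Z|/M_{s+1})$ elements of $Z$. For $L\in\mathcal A_l$ this is trivial.

Now start with the candidate set $X_0$, and move the smallest candidate to $Y$, $n$ times. Whenever a new tuple appears in $Y$, beginning with the empty one, shrink the candidate set so that (a) and (b) hold on it for this tuple. We shrink $O(n^R)$ times, each time by a factor $O(M_{s+1})$. As $M_s=M_{s+1}^{n^{R+2}}$, more than $M_{s+1}$ candidates always remain.
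\end{proof}

\section{Proof outline}\label{sec:outline}

As in \cite{BM,JT,AT}, we write each defining polynomial as a sum of terms, one of which dominates the rest on a suitable subset. The proof has three steps, and each costs one exponential.

First, we treat all affine functions on $\R^d$ at once. We show that on a subset of size $(\log N)^{\Omega(1)}$, they form a direct sum $\R\oplus U^-\oplus U^+$, where every function in $U^-$ essentially decays exponentially, and every function in $U^+$ grows exponentially. For $d=1$, this amounts to finding a shifted-exponential subsequence as in \cite{JT,AT}. A related structure theorem for vector sequences was proved by P\'or \cite{Por}; the point here is the single exponential cost. After a Veronese mapping, each polynomial becomes a sum of terms, each involving at most $D$ vertices, and each decaying or growing in every variable. A comparison of two terms can still involve $2D$ vertices.

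Second, we make the \emph{rates} of decay and growth exponential as well. The logarithm of the ratio of two terms then behaves like
$$h(x_K)+\gamma(x_i),$$
where $K$ is a set of at most $D-1$ variables that the terms share, $i\notin K$, and $\gamma$ is a signed scale. The sign of this expression has arity at most $D$, which already gives the height $D+1$ for $D\geq 2$. By running the Erd\H{o}s--Rado argument at the same time, we reduce the arity to $D-1$, except when $i$ comes after all elements of $K$.

Third, we show that in this exceptional case, one more Erd\H{o}s--Rado step removes two variables at once. This leaves colorings of arity $D-2$. For $D\geq 4$, Theorem \ref{thm:semi} handles them with $D-4$ further exponentials.

\section{Low-degree semialgebraic hypergraphs}\label{sec:upper}

\subsection{Contracting and expanding functions}

\begin{definition}
Let $U$ be a space of real functions on $X$ of dimension at most $d$, with a Euclidean norm $\|\cdot\|_x$ for each $x\in X$. We say that $U$ is \textbf{contracting} if for every $L\in U$,
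\begin{itemize}
\item[(C1)] $|L(x)|\leq\|L\|_x$ for all $x$;
\item[(C2)] $\|L\|_x\geq 2\|L\|_y$ for all $x<y$;
\item[(C3)] $\max_{l}|L(x_l)|\geq\|L\|_y$ for all $x_1<\dots<x_d<y$.
\end{itemize}
It is \textbf{expanding} if it is contracting for the reversed order.
\end{definition}

By (C3), a nonzero $L\in U$ has at most $d$ zeros. Both properties pass to subsets of more than $d$ elements. The goal of this subsection is the following lemma.

\begin{lemma}\label{lem:step1}
Let $X\subset\R^d$ be an ordered set with no $d+1$ points on a hyperplane. On some subset of size $(\log|X|)^{\Omega(1)}$, the space of affine functions is a direct sum $U^0\oplus U^-\oplus U^+$, where $U^0$ consists of the constants, $U^-$ is contracting and $U^+$ is expanding.
\end{lemma}

For $A\subset X$ with $|A|>d$, the width $w_A(L)=\max_{x,y\in A}|L(x-y)|$ is a norm on the linear functions $L$. Put $c_0=5d^2$, and let $\rho(A,B)$ be the largest dimension of a subspace on which $w_A\geq c_0w_B$. Then $\rho$ is nondecreasing in $A$ and nonincreasing in $B$ with respect to inclusion. We use two standard facts.

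\begin{itemize}
\item[(W1)] For $|A_0|=d+1$, let $\bx(A_0)$ be the set of points whose barycentric coordinates with respect to $A_0$ lie in $[-1,1]$. If $A_0\subset A$ spans a simplex of maximum volume, we call it a \emph{core} of $A$. Then $A\subset\bx(A_0)$, so $w_A\leq 2d\,w_{A_0}$. For constant $\eps>0$, a grid cuts $\bx(A_0)$ into $O(1)$ cells of width at most $\eps w_{A_0}$.
\item[(W2)] By John's theorem, there is a Euclidean norm between $w_A$ and $\sqrt d\,w_A$. We fix one and call it the \emph{John norm} of $A$. Diagonalizing the John norms of $A$ and $B$ simultaneously, we see that $w_A\leq dc_0w_B$ on some subspace of dimension at least $d-\rho(A,B)$.
\end{itemize}

\begin{lemma}\label{lem:signature}
For $X$ as in Lemma \ref{lem:step1}, there are $S\subset X$ of size $(\log|X|)^{\Omega(1)}$, a number $\theta$ with $d/|S|<\theta\leq|S|^{-\Omega(1)}$, and $k\in\{0,\dots,d\}$ such that
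$$\rho(A,B)\geq k\qquad\text{and}\qquad\rho(B,A)\geq d-k$$
whenever $A<B$ are subsets of $S$ of size at least $2\theta|S|$.
\end{lemma}

\begin{proof}
Let $\theta=(\log|X|)^{-c}$ for a small constant $c>0$, let $b=\lceil(d+2)\theta^{-d-1}\rceil$ and $\eta=b^{-d-4}$. We construct sets $X_1\supset\dots\supset X_{b+1}$ and \emph{blocks} $Y_1<\dots<Y_b$ of size $b$, with $Y_j\subset X_j$.

In round $j$, start with the right half of $X_{j-1}$, or with $X$ if $j=1$. Suppose that for some $(d+1)$-element set $A_0\subset Y_1\cup\dots\cup Y_{j-1}$, the value $\rho(A_0,\cdot)$ can be increased by passing to at least an $\eta$-fraction of the current set. Then pass to such a subset, and repeat. This stops after at most $db^{2d+2}$ steps, and we call the result $X_j$. All rounds together shrink the set by a factor $2^{b^{O(1)}}$, which is at most $\sqrt{|X|}$ if $c$ is small.

Choose $Y_j$ at random from the left half of $X_j$. Call a $(d+1)$-element set $B_0$ \emph{light} if $\bx(B_0)$ contains less than a $b^{-d-3}$-fraction of this half. The expected number of pairs $(B_0,y)$ with $B_0\subset Y_j$ light and $y\in (Y_j\setminus B_0)\cap\bx(B_0)$ is at most $b^{d+2}b^{-d-3}<1$. Fix $Y_j$ with no such pair.

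We claim that if $A\subset Y_1\cup\dots\cup Y_{j-1}$, $|A|>d$, and $B\subset Y_j$, $|B|\geq d+2$, then
\begin{equation}\label{eq:dual}
\rho(B,A)\geq d-\rho(A,X_j).
\end{equation}
Indeed, a core of $B$ is not light. So (W1) gives $X'\subset X_j$ with $|X'|\geq\eta|X_j|$ and $w_{X'}\leq w_B/(2d^2c_0^2)$. If $A_0$ is a core of $A$, then $\rho(A_0,X')=\rho(A_0,X_j)\leq\rho(A,X_j)$ by the choice of $X_j$. By (W2), on a subspace of dimension at least $d-\rho(A,X_j)$ we have $w_A\leq 2d\,w_{A_0}\leq 2d^2c_0w_{X'}\leq w_B/c_0$. This proves \eqref{eq:dual}.

Define the \emph{rank} of $A\subset Y_1\cup\dots\cup Y_b$ as $\rho(A,X_{j+1})$, where $Y_j$ is the last block meeting $A$. Passing to a subset cannot increase the rank. Hence there is a set $S$ with $|S|\geq\theta^db^2$, all of whose subsets of size at least $\theta|S|$ have the same rank $k$. Note that $\theta|S|\geq(d+2)b$ and $|S|\leq b^2$.

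Let $A<B$ be as in the statement. Removing from $A$ the last block that it meets leaves a set $A'$ of rank $k$. The set $X_{j+1}$ in the definition of the rank of $A'$ contains $B$, so $\rho(A,B)\geq k$. Also, some block $Y_l>A$ contains at least $d+2$ elements of $B$. As $\rho(A,X_l)$ is at most the rank of $S$, \eqref{eq:dual} gives $\rho(B,A)\geq d-k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step1}]
Take $S,\theta,k$ from Lemma \ref{lem:signature}, and call a subset of $S$ \emph{dense} if its size is at least $2\theta|S|$. Cut $S$ into thirds $S_1<S_2<S_3$. Let $E$ be a subspace of dimension $d-k$ on which $w_{S_3}\geq c_0w_{S_2}$, and let $V^-$ be its orthogonal complement in the John norm of $S_3$. We show that
\begin{equation}\label{eq:width}
w_A(L)\geq 2d^2w_B(L)\qquad\text{for all $L\in V^-$ and all dense $A<B$ in $S_2$.}
\end{equation}
Let $L\neq 0$. As $\rho(A,B\cup S_3)\geq k$, the space $E+\R L$ of dimension $d-k+1$ contains a nonzero function on which $w_A\geq c_0w_{B\cup S_3}$. This function is not in $E$, so we may take it to be $L+L'$ with $L'\in E$. Put $\mu=w_{B\cup S_3}(L+L')$. By orthogonality, $w_{S_3}(L')\leq\sqrt d\,\mu$, and so $w_{S_2}(L')\leq\mu$. Therefore $w_A(L)\geq(c_0-1)\mu$ and $w_B(L)\leq 2\mu$, which gives \eqref{eq:width}.

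By symmetry, there is a subspace $V^+$ of dimension $d-k$ on which $w_B\geq 2d^2w_A$ for all dense $A<B$ in $S_2$. Clearly $V^-\cap V^+=0$. Add a constant to each member of $V^-$ so that it vanishes at $\max S_2$, and call the resulting space $U^-$. Define $U^+$ from $V^+$ using $\min S_2$. Then $U^0\oplus U^-\oplus U^+$ is the space of all affine functions.

Let $S'$ be the middle third of $S_2$. For $y\in S'$ and $L\in U^-$, let $\|L\|_y$ be the John norm of $\{z\in S_2:z\geq y\}$, evaluated at the linear part of $L$. Then (C1) holds. By \eqref{eq:width}, (C2) holds whenever $S_2\cap[x,y)$ is dense, hence for almost all pairs in $S'$. Also by \eqref{eq:width}, for fixed $y$ and $L\neq 0$, the set
$$\{x\in S':x<y,\ |L(x)|<d\|L\|_y\}$$
is not dense. If $k\geq 1$, fix for every $(k-1)$-element subset of $S'$ a nonzero member of $U^-$ vanishing on it. Given $x_1<\dots<x_k<y$, let $L_l$ be the member fixed for $\{x_1,\dots,x_k\}\setminus\{x_l\}$. Almost all such tuples satisfy $|L_l(x_l)|\geq d\|L_l\|_y$ for all $l$. In that case $L_1,\dots,L_k$ is a basis of $U^-$, every $L\in U^-$ equals $\sum_l L(x_l)L_l/L_l(x_l)$, and thus $\|L\|_y\leq\max_l|L(x_l)|$.

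The same argument applies to $U^+$, and Lemma \ref{lem:del} gives the required polynomial subset of $S'$.
\end{proof}

\subsection{Rates of decay and growth}

Let $U$ be contracting or expanding, and let $e=\dim U$. For $L\neq 0$ and $x\leq y$, define
$$\ell_L(x,y)=\bigl|\log\|L\|_x-\log\|L\|_y\bigr|,\qquad \lambda_k(x,y)=\min_{\dim S=k}\ \max_{0\neq L\in S}\ell_L(x,y),\qquad \Lambda_k=\lambda_1+\dots+\lambda_k.$$
By the Courant--Fischer theorem, $\lambda_1\leq\dots\leq\lambda_e$ are the values of $\ell_L(x,y)$ on a basis that is orthogonal for both norms. They are monotone in the interval $[x,y]$, and $1\leq\lambda_k\leq\Lambda_k\leq d\lambda_k$ for $x<y$. By Cauchy interlacing, $\Lambda_k(x,y)$ is the minimum over $k$-dimensional subspaces $S$ of the logarithm of the volume ratio of the larger and the smaller unit ball in $S$. For fixed $S$ this quantity is additive over consecutive intervals, so
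\begin{equation}\label{eq:super}
\Lambda_k(x,z)\geq\Lambda_k(x,y)+\Lambda_k(y,z)\qquad\text{for }x<y<z.
\end{equation}

The next two lemmas turn a gap between $\lambda_k$ and $\lambda_{k+1}$ into a splitting of $U$. This idea is familiar from the theory of dominated splittings; see Bochi and Gourmelon \cite{BG}.

\begin{lemma}\label{lem:gap}
Let $U$ be contracting, $x<y\leq z$, $\tau\geq 1$ and $1\leq k<e$. Let $S$ be a $k$-dimensional subspace on which $\ell_L(x,z)\leq\tau$, and suppose that $\lambda:=\lambda_{k+1}(x,y)\geq 20\tau$. Let $0\neq L\in U$.
\begin{itemize}
\item[(a)] If $L$ is orthogonal to $S$ in $\|\cdot\|_z$, then $\ell_L(x,y)\geq\lambda-3\tau$.
\item[(b)] If $\ell_L(x,y)\leq\lambda/2$, then $\ell_L(y,z)\leq 2\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Some $L''\in S+\R L$ has $\ell_{L''}(x,y)\geq\lambda$, and it is not in $S$. After rescaling, $L''=L+L'$ with $L'\in S$ and $\|L''\|_y=1$. Then
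$$\|L'\|_y\leq\|L'\|_x\leq 2^\tau\|L'\|_z\leq 2^\tau\|L''\|_z\leq 2^\tau.$$
Hence $\|L\|_x\geq 2^\lambda-2^\tau\geq 2^{\lambda-1}$ and $\|L\|_y\leq 2^{\tau+1}$.

(b) Write $L=L'+L''$, where $L'\in S$ and $L''$ is orthogonal to $S$ in $\|\cdot\|_z$. Then $\|L'\|_x\leq 2^\tau\|L\|_z$, so $\|L''\|_x\leq 2^{2\tau}\|L\|_x$. By (a),
$$\|L''\|_y\leq 2^{5\tau-\lambda}\|L\|_x\leq 2^{5\tau-\lambda/2}\|L\|_y\leq\|L\|_y/2.$$
Therefore $\|L\|_y\leq 2\|L'\|_y\leq 2^{\tau+1}\|L\|_z$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $U$ be contracting or expanding on $[M]$. Let $\alpha_1,\dots,\alpha_e$ be a sorted family of scales such that $\Lambda_k(x,y)$ lies between $\alpha_k(x)$ and $\alpha_k(y)$ for all $k$ and all $x<y$. Then $U$ is a direct sum of subspaces $W$, each with a Euclidean norm $\|\cdot\|_*$ and a signed scale $\gamma_W\in\{\pm\alpha_1,\dots,\pm\alpha_e\}$, such that
\begin{itemize}
\item[(a)] every nonzero $L\in W$ satisfies $\log(|L(x)|/\|L\|_*)\approx\gamma_W(x)$ for all but $O(\sqrt M)$ values of $x$;
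\item[(b)] the scales $|\gamma_W|$ of distinct summands are comparable by $\prec$;
\item[(c)] each $\gamma_W$ is decreasing if $U$ is contracting, and increasing if $U$ is expanding.
\end{itemize}
\end{lemma}

\begin{proof}
By symmetry, assume that $U$ is contracting. As $\Lambda_k\leq\Lambda_{k+1}$, either $\alpha_k$ and $\alpha_{k+1}$ are interlaced, or $\alpha_k\prec\alpha_{k+1}$. In the second case call $k$ a \emph{gap}; then $\lambda_{k+1}(x,y)\geq 20\lambda_k(1,M)$ for all $x<y$. We also count $0$ and $e$ as gaps.

Take a basis $L_1,\dots,L_e$, orthogonal for both $\|\cdot\|_1$ and $\|\cdot\|_M$, with $\ell_{L_k}(1,M)=\lambda_k(1,M)$. For consecutive gaps $j<k$, let $W$ be the span of $L_{j+1},\dots,L_k$. For nonzero $L\in W$ and $1<x<y$, we have
\begin{equation}\label{eq:rate}
\lambda_{j+1}(x,y)/2\leq\ell_L(x,y)\leq 2\lambda_k(x-1,y).
\end{equation}
The lower bound is trivial if $j=0$. Otherwise it follows from Lemma \ref{lem:gap}(a) for the elements $x,y,M$, the span of $L_1,\dots,L_j$ and $\tau=\lambda_j(1,M)$. The upper bound is trivial if $k=e$. Otherwise it follows from Lemma \ref{lem:gap}(b) for the elements $x-1,x,y$ and $\tau=\lambda_k(x-1,y)$, because $\ell_L(x-1,x)\leq\lambda_k(1,M)$.

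The scales $\alpha_{j+1}$ and $\alpha_k$ are interlaced. If they are decreasing, then $\alpha_l(x+1)\leq\Lambda_l(x,y)\leq\alpha_l(x)$ for $l\in\{j+1,k\}$, and we set $\|\cdot\|_*=\|\cdot\|_M$ and $\gamma_W=\alpha_k$. If they are increasing, then $\alpha_l(y-1)\leq\Lambda_l(x,y)\leq\alpha_l(y)$, and we set $\|\cdot\|_*=\|\cdot\|_2$ and $\gamma_W=-\alpha_k$. Now (b) and (c) hold, and \eqref{eq:rate} gives $\log(\|L\|_x/\|L\|_*)\approx\gamma_W(x)$ away from the ends of $[M]$.

Let $g=\lceil\sqrt M\rceil$. By (C2) and (C3), among any $g$ consecutive elements $x\leq M-g$, fewer than $d$ satisfy $|L(x)|<\|L\|_{x+g}$. So $\|L\|_{x+g}\leq|L(x)|\leq\|L\|_x$ with $O(\sqrt M)$ exceptions, which proves (a).
\end{proof}

\subsection{Finding the dominant term}

Let $U^-$ be contracting and $U^+$ expanding on $X$, and let $U^0$ be the space of constants. A \emph{term} with \emph{pattern} $\pi\in\{-,0,+\}^r$ is a nonzero element of $U^{\pi_1}\otimes\dots\otimes U^{\pi_r}$, viewed as a function of $r$ variables. It depends only on the variables in its \emph{support} $\{l:\pi_l\neq 0\}$, and we omit the others when convenient.

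\begin{definition}
A \textbf{threshold coloring} of arity $k$ is a coloring of $X^{(k)}$ of the form
$$(x,z)\mapsto\sgn\bigl(\log(P(x)/Q(x))+\gamma(z)\bigr),\qquad x\in X^{(k-1)},\ z>x,$$
where $\gamma$ is a signed scale, and $P,Q$ are polynomials of degree $O(1)$ in the labels that are positive on $X^{(k-1)}$.
\end{definition}

Threshold colorings are semialgebraic, since we can put $2^{\gamma(z)}$ into the label of $z$. The following is our main technical lemma.

\begin{lemma}\label{lem:step2}
Let $D\geq 2$, and let each of $f_1,\dots,f_m$ be a sum of terms with distinct patterns and with supports of size at most $D$. On some subset of size $(\log|X|)^{\Omega(1)}$, the signs of $f_1(x),\dots,f_m(x)$ are determined by the colors of the subtuples of $x$ in $O(1)$ semialgebraic colorings of arity at most $D-1$ and $O(1)$ threshold colorings of arity $D$.
\end{lemma}

\begin{proof}
Below, $B$ and $B'$ denote terms of the functions $f_1,\dots,f_m$. Nonzero members of $U^\pm$ have at most $d$ zeros. Substituting the variables one by one, we see that each term is nonzero at almost all tuples. By Lemma \ref{lem:del}, assume that no term vanishes at an increasing tuple of $X$.

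\medskip\noindent\textbf{REMOVING THE LAST VARIABLE.}
For $U\in\{U^-,U^+\}$, $w\in X$, $\tau\geq 1$ and $1\leq q\leq\dim U$, define an element $z(w,\tau,q)$ of $X$. If $U=U^+$, it is $w$. If $U=U^-$, it is the largest $z\geq w$ with $\lambda_q(w,z)\leq\tau$.

Apply Lemma \ref{lem:ER} to the spaces $U^\pm$ and to the functions $B(x,\cdot)$ obtained by fixing all variables of a nonconstant term but the last. We get sets $\mathcal A^\pm\subset U^\pm$ and a set $Y$, on which we can also require that the following do not depend on their last variable.
\begin{itemize}
\item[(E1)] The signs of all $B$ and of all $|B|-|B'|$, as functions of the variables in the supports.
\item[(E2)] The truth of $\Lambda_k(x,y)\geq\Lambda_k(y,z)$, for every $k$ and for both spaces.
\item[(E3)] The sign of $|B(x_I)|-\|B'(x_K,\cdot)\|_{z(w,\tau,q)}$. Here $I$ is the support of $B$, the support of $B'$ without its last index is a set $K\subset I$, and $z(w,\tau,q)$ refers to the space containing $B'(x_K,\cdot)$. We allow every $q$ and every $\tau=\Lambda_s(v,v')$, for any $s$ and either space. The elements $v<v'$ and $w$ are additional variables, which precede the last coordinate of $x_I$.
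\end{itemize}
Property (E3) is needed only in Case 4 below. Let $\omega'<\omega$ be the last two elements of $Y$, and remove them from $Y$. Substituting $\omega$ for the last variable shows that the sign of each term is $(D-1)$-determined.

In the same way, the colorings in (E2) are $2$-determined. By Theorem \ref{thm:semi}, we may pass to a polynomial subset on which they are constant. If $\Lambda_k(x,y)\geq\Lambda_k(y,z)$ always holds, put $\alpha_k(x)=\Lambda_k(x,\max Y)$. For $x<y<\max Y$ we then have $\alpha_k(y)\leq\Lambda_k(x,y)\leq\alpha_k(x)$, and $\alpha_k(x)\geq 2\alpha_k(y)$ by \eqref{eq:super}. If it never holds, put $\alpha_k(x)=\Lambda_k(\min Y,x)$, which has the symmetric properties.

Delete the two ends of $Y$, and use Lemma \ref{lem:sort} to sort the scales of both spaces together. Identify the resulting polynomial subset with $[M]$, and split $U^-$ and $U^+$ by Lemma \ref{lem:split}.

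\medskip\noindent\textbf{LEADING COMPONENTS.}
Let $B$ be a nonconstant term, and write its input as $(x,z)$, where $z$ is the last variable. By Lemma \ref{lem:ER}(b), there is a member $A=A_x$ of the appropriate set $\mathcal A^\pm$ such that $|B(x,z)|$ is within a factor 2 of $|B_A(x,z)|$, where
$$B_A(x,z):=B(x,\omega)\,A(z)/A(\omega).$$
By $(*)$, $A_x$ is the only member for which the values of $\log|B(x,\cdot)/A|$ at $\omega'$ and $\omega$ differ by at most 1. So $x\mapsto A_x$ is a semialgebraic coloring.

For fixed $A$, the splittings of $U^\pm$ express $B_A$ as a sum of nonzero \emph{components} $T\in\bigotimes_{l\in I}W_l$, where $I$ is the support of $B$. The \emph{leading component} of $B$ at $(x,z)$ is the component of $B_{A_x}$ of largest absolute value at $(x,z)$. Up to the factor $A(\omega)$, it is the product of the largest component of $B(\cdot,\omega)$ at $x$ and the largest component of $A_x$ at $z$; we break ties in each factor by a fixed rule. Hence the choice of the leading component is $(D-1)$-determined. A constant term is its own leading component.

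The norms $\|\cdot\|_*$ induce Euclidean norms on tensor products. For a component $T$ and $K\subset I$, almost all tuples $x$ satisfy $T(x_K,\cdot)\neq 0$ and
\begin{equation}\label{eq:tensor}
\log|T(x)|=\log\|T(x_K,\cdot)\|_*+\sum_{l\in I\setminus K}\xi_l,\qquad\xi_l\approx\gamma_{W_l}(x_l).
\end{equation}
To see this, substitute the variables one at a time. At each step, expand in orthonormal bases of the factors that remain after this step, and apply Lemma \ref{lem:split}(a) to the $O(1)$ nonzero coefficients, which are members of $W_l$.

Two distinct components $T,T'$ of $B_A$ use different summands of the same space at some index $l$. By Lemma \ref{lem:split}(b) and \eqref{eq:tensor} with $K=I\setminus\{l\}$, we get $\log|T/T'|=c(x_K)+\xi$ with $\xi\approx\gamma(x_l)$ for a signed scale $\gamma$. By \eqref{eq:generic}, this has absolute value at least $M$ for almost all tuples. Therefore, at almost all tuples, $|B|$ is within a constant factor of the absolute value of its leading component.

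\medskip\noindent\textbf{COMPARING TWO TERMS.}
Let $B,B'$ have patterns $\pi\neq\pi'$. Put $K=\{l:\pi_l=\pi'_l\neq 0\}$, so $|K|\leq D-1$, and let
$$\Psi(x)=\log|B(x)/B'(x)|,$$
where $x$ is indexed by the union of the supports. Fix components $T,T'$, and consider only tuples at which they are the leading components of $B,B'$. Apart from a polynomially small fraction of all tuples, \eqref{eq:tensor} gives
$$\Psi(x)=h(x_K)+\sum\pm\xi_l+O(1),\qquad h(x_K):=\log\frac{\|T(x_K,\cdot)\|_*}{\|T'(x_K,\cdot)\|_*}.$$
The sum is nonempty, and has one summand for each index outside $K$ in each of the two supports.

Among the summands, take those whose scales lie in the highest class with respect to $\prec$. Let $i$ be the smallest of their indices if these scales are decreasing, and the largest if they are increasing. Let $\gamma$ be the signed scale of such a summand with index $i$, including the sign $\pm$ in front of it. There may be a second such summand with index $i$. In that case one comes from $U^-$ and the other from $U^+$, one is added and the other is subtracted, so they have the same sign by Lemma \ref{lem:split}(c).

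In almost all tuples, the coordinates are at distance at least $M^{2/3}$ from each other and from the ends of $[M]$. Then all the remaining summands are negligible. So $\Psi(x)=h(x_K)+\xi$ with $\xi\approx\gamma(x_i)$. As $i\notin K$, we can apply \eqref{eq:generic}. Again apart from a polynomially small fraction of all tuples,
\begin{equation}\label{eq:sign}
\sgn\Psi(x)=\sgn\bigl(h(x_K)+\gamma(x_i)\bigr)\qquad\text{and}\qquad|\Psi(x)|\geq|\xi|/2\geq M.
\end{equation}

By Lemma \ref{lem:del}, there is a polynomial subset $Z\subset[M]$ on which all the above statements hold without exceptions, for all choices of terms and components. By the pigeonhole principle, we may also assume that each $A\in\mathcal A^\pm$ has the same largest component at all points of $Z$. Then on $Z$, the leading component of a term does not depend on its last variable. Let $Z_0$ be the set of the last $d+2$ elements of $Z$. We show that $Z\setminus Z_0$ satisfies the lemma.

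By \eqref{eq:sign}, each nonzero $f_j$ has the sign of its largest term. The signs of terms and the choices of leading components are $(D-1)$-determined. So it suffices to describe $\sgn\Psi$ by the permitted colorings for each fixed pair $T,T'$.

\smallskip\noindent\emph{Case 1: $|K|\leq D-2$.} By \eqref{eq:sign}, the sign is given by a semialgebraic coloring of arity at most $D-1$.

\smallskip\noindent\emph{Case 2: $|K|=D-1$ and $i>\max K$.} The squared norms in the definition of $h$ are positive polynomials in suitable labels. So the sign of $2h(x_K)+2\gamma(x_i)$ is a threshold coloring of arity $D$.

\smallskip
In the remaining cases, $|K|=D-1$ and $i<k:=\max K$. By symmetry, assume that the support of $B$ is $K\cup\{i\}$.

\smallskip\noindent\emph{Case 3: the last index in the support of $B'$ is $k$.} Neither the leading components nor, by (E1), the sign of $\Psi$ depend on $x_k$. So we may substitute $x_k=\max Z$ in \eqref{eq:sign}, which leaves a semialgebraic coloring of arity $D-1$.

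\smallskip\noindent\emph{Case 4: the support of $B'$ is $K\cup\{j\}$ with $j>k$.} Put $L=B'(x_K,\cdot)$, which belongs to $U=U^{\pi'_j}$. We will replace $|L(x_j)|$ by a norm of $L$ that is selected by $x_i$ alone.

The scale $\alpha=|\gamma|$ belongs to some $\Lambda_s$ of one of the two spaces. Let $g=\lceil M^{3/5}\rceil$. Put $v=x_i+g$ if $\alpha$ is decreasing, and $v=x_i-g$ if it is increasing. Let
$$w=x_i+2g\qquad\text{and}\qquad\tau=\Lambda_s(v,v+1).$$
Then $v,v+1,w<x_k$. Since $\tau$ lies between $\alpha(v)$ and $\alpha(v+1)$, we have $\min\alpha=o(\tau)$, and $\tau=o(|\Psi(x)|)$ by \eqref{eq:sign}, as $M\to\infty$.

Call a scale \emph{slow} if it is $\prec\alpha$, or if it is decreasing and interlaced with $\alpha$. By the choice of $i$, the scale of $T'$ at the index $j$ is slow. Also, $T'$ is the leading component of $B'$ at $(x_K,z)$ for every $z\in Z$ with $z>x_k$. So by \eqref{eq:tensor}, the values $\log|L(z)|$ for these $z$ differ from each other by at most $\tau$. Let $y<y'$ be the last two elements of $Z_0$ if $U=U^-$, and the first two if $U=U^+$. By (C1) and (C3), both $\|L\|_y$ and $\|L\|_{y'}$ lie between the minimum and the maximum of $|L|$ on $Z_0$. Hence
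\begin{equation}\label{eq:slow}
\ell_L(y,y')\leq\tau,\quad\text{and both $\log\|L\|_y$ and $\log\|L\|_{y'}$ are within $\tau$ of $\log|L(x_j)|$.}
\end{equation}

Consider the scales $\alpha_1,\dots,\alpha_e$ of $U$. If $\alpha_l$ is slow, then $\lambda_l(w,M)\leq\tau$. Otherwise $\alpha\prec\alpha_l$, or $\alpha_l$ is increasing and interlaced with $\alpha$; in both cases $\lambda_l(y,y')\geq 20\tau$. So the slow scales are $\alpha_1,\dots,\alpha_q$ for some $q\geq 1$, which does not depend on $x$. Let $z^*=z(w,\tau,q)\in X$.

If $U=U^-$, then $z^*\geq y'$ and $\lambda_q(y,z^*)\leq\tau$. Lemma \ref{lem:gap}(b), applied in $X$ to $y,y',z^*$, gives $\ell_L(y',z^*)\leq 2\tau$. If $U=U^+$, then $z^*=w$, and the same lemma for the reversed order, applied to $y',y,w$, gives $\ell_L(w,y)\leq 2\tau$. (If $q=e$, these bounds are immediate.) Together with \eqref{eq:slow}, we get
$$\log\|L\|_{z^*}=\log|B'(x)|+O(\tau).$$
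As $\tau=o(|\Psi(x)|)$, the sign of $\Psi(x)$ is the sign of $|B(x)|-\|B'(x_K,\cdot)\|_{z^*}$. By (E3), this sign does not change if we replace $x_k$ by $\omega$. The element $z^*$ depends only on $x_i$, so we can put the Gram matrix of $\|\cdot\|_{z^*}$ into the label of $x_i$. The result is a semialgebraic coloring of the $D-1$ variables with indices in $(K\setminus\{k\})\cup\{i\}$.
\end{proof}

\subsection{Removing two variables at once}

\begin{lemma}\label{lem:step3}
Let $k\geq 3$. Given $O(1)$ threshold colorings of arity $k$ and $O(1)$ semialgebraic colorings of arity at most $k-1$ on $X$, there is a subset of size $(\log|X|)^{\Omega(1)}$ on which all of them are $(k-2)$-determined.
\end{lemma}

\begin{proof}
Write each threshold coloring as $\sgn(h(x,y)+\gamma(z))$, where $h=\log(P/Q)$, $x\in X^{(k-2)}$ and $x<y<z$. All the functions $P(x,\cdot)$ and $Q(x,\cdot)$ lie in one space of dimension $O(1)$. Apply Lemma \ref{lem:ER} to them, and let $\mathcal A$ be the family it provides. On the resulting set $Y$, we also make the following independent of their last variable: the given colorings, the signs of the functions $h$, and the truth of
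\begin{equation}\label{eq:triple}
|b(y)-b(y')|\leq|\gamma(z)|\qquad(y<y'<z)
\end{equation}
for every $\gamma$ and every $b=\log|A/A'|$ with $A,A'\in\mathcal A$.

Substitute the last element of $Y$ for the last variable, and remove it. Then the colorings of arity at most $k-1$ become $(k-2)$-determined, and \eqref{eq:triple} becomes $2$-determined. By Theorem \ref{thm:semi}, after replacing $Y$ by a polynomial subset, each instance of \eqref{eq:triple} holds always or never.

Fix a threshold coloring and a tuple $x$. By Lemma \ref{lem:ER}(b), there are a number $c$ and one of the functions $b$ such that $|h(x,y)-c-b(y)|\leq 1$ for all $y>x$. There are two cases.

Suppose that \eqref{eq:triple} always holds for this $b$. Let $x<y<y'$, where $y'$ is not among the last five elements of $Y$, and put $\mu=\min_{z>y'}|\gamma(z)|\geq 1$. Then $|h(x,y)-h(x,y')|\leq\mu+2\leq 3\mu$, while the values $\gamma(z)$ with $z>y'$ are at least $\mu$ apart. So for some $z>y'$, the tuples $(x,y,z)$ and $(x,y',z)$ have the same color. Since the color does not depend on $z$, it does not depend on $y$ either.

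Suppose that \eqref{eq:triple} never holds, and fix $z$. For the elements $y<z$ with $|h(x,y)|\leq|\gamma(z)|$, the values $b(y)$ lie in an interval of length $4|\gamma(z)|$ and are more than $|\gamma(z)|$ apart. So there are at most four such $y$. For all other $y$, the color of $(x,y,z)$ is the sign of $h(x,y)$, which depends only on $x$.

Remove the last five elements of $Y$, and use Lemma \ref{lem:del} to avoid the exceptional tuples of the second case. On the resulting polynomial subset, the color of $(x,y,z)$ depends only on $x$. Substituting its last two elements for $y,z$, and removing them, gives a semialgebraic coloring of arity $k-2$.
\end{proof}

\subsection{Proof of the upper bound}

The case $D=1$ is the theorem of Jin and Tomon \cite{JT}, so let $D\geq 2$. Consider a hypergraph on an ordered set $X$ of $N$ points, defined by $f_1,\dots,f_m$. After subtracting a small positive constant from each $f_j$, we may assume that no $f_j$ vanishes on $X^{(r)}$.

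Replace each point by the vector of its nonconstant monomials of degree at most $D$, and let $d$ now denote the new dimension. Then each $f_j$ becomes a sum of products of affine functions of at most $D$ distinct vertices. A small perturbation puts the points in general position and changes no sign.

Apply Lemma \ref{lem:step1}, and expand every affine factor along $U^0\oplus U^-\oplus U^+$. After collecting products with equal patterns, each $f_j$ is a sum of terms with supports of size at most $D$. By Lemma \ref{lem:step2}, on a set of size $(\log\log N)^{\Omega(1)}$ the signs of the $f_j$ are determined by semialgebraic colorings of arity at most $D-1$ and threshold colorings of arity $D$. If $D=2$, Theorem \ref{thm:semi} gives a polynomial subset that is homogeneous for all of them. It is a clique or an independent set, and its size $n$ satisfies $N\leq\tw_3(n^{O(1)})$.

If $D\geq 3$, Lemma \ref{lem:step3} gives a set of size $N'=(\log\log\log N)^{\Omega(1)}$ on which the signs are $(D-2)$-determined. For $D=3$, the pigeonhole principle gives a homogeneous set of size $n=\Omega(N')$, so $N\leq\tw_4(n^{O(1)})$. For $D\geq 4$, Theorem \ref{thm:semi} gives one with $N'\leq\tw_{D-3}(n^{O(1)})$, so $N\leq\tw_D(n^{O(1)})$.\qed

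\section{Lower bounds}\label{sec:lower}

For each $D$, it suffices to treat one triple $(r,d,m)$, since unused vertices, coordinates and polynomials change the size of the largest homogeneous set by $O(1)$.

For $D\geq 4$, we use the theorem of B\'ar\'any, Matou\v{s}ek and P\'or \cite[Theorem 1.3]{BMP}: there is a sequence of $\tw_D(\Omega(n))$ points in general position in $\R^D$ with no subsequence of length $n$ whose $(D+1)$-tuples all have the same orientation. Hence $R_{D+1}^{D,D,1}(n)\geq\tw_D(\Omega(n))$. For $D=1$, homogeneous sets for the relation $x+z\geq 2y$ on $[N]^{(3)}$ have size $O(\log N)$, because the distances from one of their endpoints grow geometrically; see also \cite{JT}.

For $D\in\{2,3\}$, it is enough to give $O(1)$ colorings of arity at most 8, each by the sign of a polynomial of degree at most $D$, with no large common homogeneous set. Indeed, let a 9-tuple be an edge if it is homogeneous for all of them. This hypergraph is defined by $O(1)$ polynomials of degree at most $D$. Its cliques of size at least 9 are homogeneous, and its independent sets have size $O(1)$ by Ramsey's theorem. A reduction of this kind appears in \cite{BM}.

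We use the Erd\H{o}s--Hajnal stepping-up construction in the algebraic form of \cite{CFPSS,EMRS}. For an ordered set $A$, order $\{0,1\}^A$ lexicographically, and let $\delta(x,x')\in A$ be the first coordinate in which $x$ and $x'$ differ. For $x<x'<x''$, the elements $\delta(x,x')$ and $\delta(x',x'')$ are distinct, and $\delta(x,x'')$ is the smaller one. Call a set a \emph{comb} if the truth of $\delta(x,x')<\delta(x',x'')$ is the same for all its increasing triples. A comb can be listed in increasing or decreasing order as $x_1,\dots,x_s$ so that $\delta(x_i,x_j)=\delta_i$ for all $i<j$, where $\delta_1<\dots<\delta_{s-1}$. In particular, $s\leq|A|+1$.

\subsection{Degree 2}

This is a variant of the one-dimensional constructions in \cite{BM,CFPSS}. Map $x\in\{0,1\}^{[2^n]}$ to $p(x)=\sum_l x(l)\eta^l$, where $\eta>0$ is small. Writing $p_i=p(x_i)$, color increasing tuples by the signs of
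$$p_1-2p_2+p_3\qquad\text{and}\qquad(p_2-p_1)(p_6-p_5)-2(p_4-p_3)^2.$$
A homogeneous set $x_1<\dots<x_{2s}$ is a comb by the first coloring, so the integers $\delta(x_{2i-1},x_{2i})$ form a strictly monotone sequence. By the second coloring, they form a subset of $[2^n]$ that is homogeneous for $a+c\geq 2b$. Hence $s=O(n)$, while there are $\tw_3(n)$ points.

\subsection{Degree 3}

Let $Z=\{0,1\}^{[n]}$, $Y=\{0,1\}^Z$ and $X=\{0,1\}^Y$, so $|X|=\tw_4(n)$. We show that a homogeneous set in $X$ yields a comb in $Y$, and then a comb in $Z$. The last step uses a threshold coloring that is hidden in the ratio of two cubic polynomials. In this subsection, $n$ is fixed, $\omega\to\infty$ is a real parameter, and asymptotic notation refers to $\omega$.

\medskip\noindent\textbf{THE SET $Z$.}
Identify $Z$ with $[2^n]$, preserving the order, and put $c_z=10^{2^n-z}$. For $z<z'$, let $e(z,z')$ be the largest element of $Z$ that agrees with $z$ in all coordinates before $\delta(z,z')$. Then $e(z,z')\geq z'$, and for $z<z'<z''$,
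\begin{equation}\label{eq:e}
z''\leq e(z,z')\quad\Longleftrightarrow\quad\delta(z,z')<\delta(z',z'').
\end{equation}
Put $\kappa(z,z')=c_{e(z,z')}/2$ and $q_z=\sum_{l<z}\omega^{-\kappa(l,l+1)}$. As $e(z,z')$ is the maximum of $e(l,l+1)$ over $z\leq l<z'$, we have
$$q_{z'}-q_z=\Theta(\omega^{-\kappa(z,z')}),\qquad\kappa(z,z')\leq c_{z'}/2,\qquad q_z=o(1).$$

\medskip\noindent\textbf{THE SET $Y$.}
For $y\in Y$, let
$$a(y)=\sum_{z\in Z}y(z)c_z,\qquad p(y)=(p_1(y),p_2(y))=\sum_{z\in Z}y(z)\,\omega^{c_z}(1,q_z).$$
If $y<y'$ and $z=\delta(y,y')$, then
\begin{equation}\label{eq:diff}
\tfrac89c_z\leq a(y')-a(y)\leq\tfrac{10}9c_z,\qquad p(y')-p(y)=\omega^{c_z}\bigl((1,q_z)+O(\omega^{-0.9c_z})\bigr).
\end{equation}
Define
\begin{align*}
E(y_1,y_2,y)&=p_1(y_1)-2p_1(y_2)+p_1(y),\\
F(y_1,y_2,y)&=\det\bigl(p(y_2)-p(y_1),\,p(y)-p(y_2)\bigr),\\
G(y_1,y_2,y)&=\bigl(p_1(y_2)-p_1(y_1)\bigr)\bigl(p_1(y)-p_1(y_2)\bigr).
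\end{align*}
With $\nu=(1,p_1,p_2,p_1^2)$, each of these is a trilinear form in $\nu(y_1),\nu(y_2),\nu(y)\in\R^4$. We use the same letters for the forms. Suppose that $z_1=\delta(y_1,y_2)$ is smaller than $z_2=\delta(y_2,y)$. By \eqref{eq:diff},
\begin{equation}\label{eq:FG}
|F(y_1,y_2,y)|=\Theta(\omega^{c_{z_1}+c_{z_2}-\kappa(z_1,z_2)}),\qquad|G(y_1,y_2,y)|=\Theta(\omega^{c_{z_1}+c_{z_2}}).
\end{equation}
Both are $\Omega(\omega^{c_{z_1}})$. Replacing $y$ by an arbitrary $y'>y$ changes $F$ and $G$ by $O(\omega^{c_{z_1}+c_z})$, where $z=\delta(y,y')$. Since $2a(y')-2a(y)\geq\frac{16}9c_z$, we get
\begin{equation}\label{eq:tail}
\omega^{-2a(y')}F(y_1,y_2,y')=o\bigl(\omega^{-2a(y)}|F(y_1,y_2,y)|\bigr)\qquad\text{for all }y'>y,
\end{equation}
and the same holds for $G$.

\medskip\noindent\textbf{THE SET $X$.}
Let $\#y$ be the position of $y$ in $Y$, and let $\eta>0$ be sufficiently small with respect to $\omega$. Represent $x\in X$ by the point $(v(x),u(x))\in\R^8$, where
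$$v(x)=\sum_{y\in Y}x(y)\,\eta^{\#y}\nu(y),\qquad u(x)=\sum_{y\in Y}x(y)\,\omega^{-2a(y)}\nu(y).$$
For an increasing tuple $(x_1,x_2,\dots)$, write $v_i=v(x_{2i})-v(x_{2i-1})$ and $u_i=u(x_{2i})-u(x_{2i-1})$. We color by the signs of the following polynomials of degree at most 3:
\begin{itemize}
\item[(i)] the first coordinate of $v(x_1)-2v(x_2)+v(x_3)$;
\item[(ii)] $E(v_1,v_2,v_3)$;
\item[(iii)] $F(v_i,v_j,u_k)\pm G(v_i,v_j,u_l)$, for all permutations $(i,j,k,l)$ of $(1,2,3,4)$.
\end{itemize}

Let $x_1<\dots<x_{2s}$ be homogeneous. By (i), it is a comb, so the elements $y_i=\delta(x_{2i-1},x_{2i})$ form a strictly monotone sequence in $Y$. As $\eta\to 0$, we have $\eta^{-\#y_i}v_i\to\nu(y_i)$. So by (ii) and \eqref{eq:diff}, $\{y_1,\dots,y_s\}$ is a comb. After reversing the numbering of the $s$ pairs if necessary, $\delta(y_i,y_j)=z_i$ for all $i<j$, where $z_1<\dots<z_{s-1}$.

Let $i<j<k<s$, and write $\{k,s\}=\{l,l'\}$ with $y_l<y_{l'}$. Which of $k$ and $s$ plays the role of $l$ does not depend on $k$. The vector $u_l$ is $\omega^{-2a(y_l)}\nu(y_l)$ plus a combination of the vectors $\omega^{-2a(y)}\nu(y)$, $y>y_l$, with coefficients in $\{-1,0,1\}$, and similarly for $u_{l'}$. So \eqref{eq:FG} and \eqref{eq:tail} give
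$$\frac{|F(v_i,v_j,u_l)|}{|G(v_i,v_j,u_{l'})|}=\Theta\bigl(\omega^{2a(y_{l'})-2a(y_l)-\kappa(z_i,z_j)}\bigr).$$
As $\delta(y_l,y_{l'})=z_k$, \eqref{eq:diff} shows that the exponent is positive if $z_k\leq e(z_i,z_j)$, and negative otherwise. The signs in (iii) determine whether the ratio exceeds 1. Hence, for large $\omega$, the truth of $z_k\leq e(z_i,z_j)$ is the same for all $i<j<k<s$. By \eqref{eq:e}, $\{z_1,\dots,z_{s-1}\}$ is a comb in $Z$, so $s\leq n+2$.

Thus we have $\tw_4(n)$ points with no homogeneous set of size $2n+6$. This completes the proof of Theorem \ref{thm:main}.\qed

\begin{thebibliography}{99}

\bibitem{AT} A. Adibelli and I. Tomon, Ramsey theory of low-degree semialgebraic relations, arXiv:2602.18316 (2026).

\bibitem{APPRS} N. Alon, J. Pach, R. Pinchasi, R. Radoi\v{c}i\'c and M. Sharir, Crossing patterns of semi-algebraic sets, \emph{J. Combin. Theory Ser. A} 111 (2005), 310--326.

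\bibitem{BMP} I. B\'ar\'any, J. Matou\v{s}ek and A. P\'or, Curves in $\R^d$ intersecting every hyperplane at most $d+1$ times, \emph{J. Eur. Math. Soc.} 18 (2016); arXiv:1309.1147.

\bibitem{BG} J. Bochi and N. Gourmelon, Some characterizations of domination, \emph{Math. Z.} 263 (2009), 221--231.

\bibitem{BM} B. Bukh and J. Matou\v{s}ek, Erd\H{o}s--Szekeres-type statements: Ramsey function and decidability in dimension 1, \emph{Duke Math. J.} 163 (2014); arXiv:1207.0705.

\bibitem{CFPSS} D. Conlon, J. Fox, J. Pach, B. Sudakov and A. Suk, Ramsey-type results for semi-algebraic relations, \emph{Trans. Amer. Math. Soc.} 366 (2014), 5043--5065.

\bibitem{EMRS} M. Eli\'a\v{s}, J. Matou\v{s}ek, E. Rold\'an-Pensado and Z. Safernov\'a, Lower bounds on geometric Ramsey functions, \emph{SIAM J. Discrete Math.} 28 (2014); arXiv:1307.5157.

\bibitem{EHR65} P. Erd\H{o}s, A. Hajnal and R. Rado, Partition relations for cardinal numbers, \emph{Acta Math. Acad. Sci. Hungar.} 16 (1965), 93--196.

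\bibitem{ER52} P. Erd\H{o}s and R. Rado, Combinatorial theorems on classifications of subsets of a given set, \emph{Proc. London Math. Soc.} (3) 2 (1952), 417--439.

\bibitem{JT} Z. Jin and I. Tomon, Ramsey numbers of semi-algebraic and semi-linear hypergraphs, \emph{J. Combin. Theory Ser. B} 163 (2023); arXiv:2208.01010.

\bibitem{Por} A. P\'or, Universality of vector sequences and universality of Tverberg partitions, arXiv:1805.07197 (2018).

\end{thebibliography}

\end{document}
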